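\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{intro}{Theorem}
\renewcommand{\theintro}{\Alph{intro}}
\newtheorem*{corollary*}{Corollary}
\numberwithin{equation}{section}

\newcommand{\cM}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\sD}{\mathsf{D}}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[A Koecher principle for the moduli space of curves]
{A Koecher principle for holomorphic forms on the moduli space of curves
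and its coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A holomorphic form on a non-compact variety need not be closed. We prove
that on the moduli space $\cM_g$ of curves of genus $g\ge3$ all holomorphic
forms, of every degree, are closed, and that the same holds on every finite
\'etale covering of $\cM_g$ in degrees at most $g-3$. We do so by showing
that these forms have logarithmic poles, unless they are of top degree.
The method also applies to twisted forms. It shows that, with one possible
exception in genus $31$, the space $\cM_g$ dominates no variety of smaller
dimension and positive Kodaira dimension.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth complex quasi-projective variety. We call a holomorphic
$p$-form on $X$ \emph{logarithmic} if it has at most logarithmic poles on a
normal crossing compactification. By Deligne \cite{Del}, logarithmic forms
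are closed and map isomorphically onto the piece $F^pH^p(X,\bC)$ of the
Hodge filtration. Hodge theory gives no such control on the other
holomorphic forms, and these can exist even when $X$ has a projective
compactification with boundary of codimension two \cite[Section 2]{FPT}.
On Siegel modular varieties of genus at least two they do not exist below
the top degree. This follows from the theorem of Freitag and Pommerening
\cite{FP}, a version of the Koecher principle for differential forms.

We are interested in the moduli stack $\cM_g$ of smooth curves. Favale,
Pirola and Torelli \cite{FPT} proved that it has no holomorphic $1$-forms
for $g\ge5$, and asked about forms of higher degree. With Naranjo
\cite{FNPT} they treated $1$-forms on some \'etale coverings, including the
spin, Prym and level two spaces, under a hypothesis on the ramification at
the boundary. Forms of small degree on the compact spaces $\Mb_{g,n}$,
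which are automatically closed, are studied in \cite{Fon,CLPW}.

Our first result needs no hypothesis on the covering
(see Theorem \ref{THM:COVERS}).

\begin{intro}
Let $X\to\cM_g$ be any finite \'etale covering and let $0<p\le g-3$. Then
every holomorphic $p$-form on $X$ is logarithmic. Hence it is closed, and
$$H^0(X,\Omega^p_X)=F^pH^p(X,\bC).$$
The same holds for algebraic $p$-forms on finite \'etale coverings of
$\cM_{g,n}$, for all $n$.
\end{intro}

In particular, for $g\ge4$, a covering has no holomorphic $1$-forms if and
only if its first Betti number is zero. So the problem of \cite{FNPT}, posed
for all coverings, is equivalent to Ivanov's question on finite index
subgroups of the mapping class group.

The argument of \cite{FPT} rests on the negativity of the normal bundle of
$\Delta_1$ along the curve traced by a moving node. On a covering the
orders of the poles are arbitrary rational numbers, and this curve no
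longer suffices. We use a whole boundary stratum instead. Among the strata
whose general curve has no component of geometric genus zero, we choose one
where the total order of pole is largest. An exchange argument then bounds
the poles of the leading coefficient well enough to apply the
Bogomolov--Sommese vanishing theorem.

On $\cM_g$ itself there is no restriction on the degree
(see Theorem \ref{THM:CLOSED}).

\begin{intro}
For $g\ge3$ every holomorphic form on $\cM_g$ is closed. Those of degree
less than $3g-3$ are logarithmic.
\end{intro}

Combined with known stability theorems for mapping class groups, Theorems A
and B give vanishing results (Corollaries \ref{COR:LEVEL} and
\ref{COR:STABLE}). These include the cases $g=3,4$ of the theorem of
\cite{FPT} for the moduli stack. In the unmarked case, both theorems also
apply to forms defined only near a complete intersection curve
(Proposition \ref{PROP:CONCAVE}).

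We then twist by negative powers of the Hodge line bundle, and obtain a
strong form of Bogomolov--Sommese vanishing (see Theorem \ref{THM:SHEAVES}).
Here $\kappa$ is the Iitaka dimension and $\Delta$ is the boundary of the
Deligne--Mumford compactification.

\begin{intro}
Let $g\ge3$, $p<3g-3$ and $(g,p)\neq(31,89)$. Then every invertible subsheaf
$L\subset\Omega^p_{\Mb_g}(\log\Delta)$ has $\kappa(L)\le0$.
\end{intro}

The delicate case is $p=3g-4$. There a pole produces two elliptic cusp
forms, whose first Fourier coefficients are proportional to $8(31-g)$ and
$-12(g+41)$. This is the origin of the excluded pair.

\begin{corollary*}
Let $g\ge3$ and let $\cM_g\dashrightarrow Y$ be a dominant rational map to
a smooth projective variety with $\dim Y<3g-3$ and $(g,\dim Y)\ne(31,89)$.
Then $\kappa(Y)\le0$. For every $g\ge3$, a smooth projective model of the
coarse moduli space is either of general type or special in the sense of
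Campana.
\end{corollary*}

This can be compared with the theorem of Gibney, Keel and Morrison
\cite{GKM} that $\Mb_g$ has no fibration which is a morphism. The last
assertion covers the genera $17\le g\le21$, where, to our knowledge, the
Kodaira dimension has not been determined.

We do not determine the space $F^pH^p(\cM_g,\bC)$ outside the stable range.
Thus we reduce the problem of \cite{FPT} to cohomology in every degree
below the top, but we do not solve it in every degree. We also do not know
whether the bound $g-3$ in Theorem A is optimal.

\section{Poles of multivalued sections}

We work over $\bC$, and moduli spaces are stacks. For $g\ge4$, the smooth
locus of the coarse space of $\cM_g$ is an open substack whose complement
has codimension at least two, so it has the same holomorphic forms.

Let $F$ be a smooth proper Deligne--Mumford stack with projective coarse
space, and let $\partial F$ be a normal crossing divisor. We write
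$\Omega_F^q(\log)$ for $\Omega^q_F(\log\partial F)$. Let $\cE$ be a vector
bundle and $A$ a $\bQ$-line bundle on $F$. A \emph{multisection} of
$\cE(A)$ is a multivalued holomorphic section on $F\setminus\partial F$,
with finitely many branches and moderate growth. Choose local frames, and
coordinates in which $\partial F=\{t_1\cdots t_j=0\}$. Then each branch is a
Laurent series in $t_1^{1/d},\dots,t_j^{1/d}$, for some fixed $d$, with
exponents bounded below. The \emph{order of pole} along a component of
$\partial F$ is minus the least exponent of its equation in any branch. We
say that there is a pole if this order is positive. Forms are always
expanded in a frame of $\Omega^q_F(\log)$. So an algebraic form on a finite
\'etale covering of $F\setminus\partial F$ is a multisection, and it is
logarithmic if it has no poles.

\begin{lemma}\label{LEM:BS}
Let $\sigma\ne0$ be a multisection of $\Omega_F^q(\log)(-A)$, with order of
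pole at most $b_D\in\bQ$ along each component $D$ of $\partial F$. Then
$q\ge\kappa(A-\sum b_DD)$.
\end{lemma}

\begin{proof}
Choose a generically finite morphism $\pi:Y\to F$ from a smooth projective
variety on which $A$ and the $b_DD$ become integral and $\sigma$ becomes
single valued. We may assume that $B=\pi^{-1}(\partial F)$ has simple normal
crossings. Logarithmic forms pull back to logarithmic forms, so $\sigma$
defines a non-zero map $\pi^*(A-\sum b_DD)\to\Omega^q_Y(\log B)$. The
Bogomolov--Sommese theorem \cite[Corollary 6.9]{EV} says that an invertible
subsheaf of $\Omega^q_Y(\log B)$ has Iitaka dimension at most $q$.
\end{proof}

We refer to \cite{ACG} for the geometry of $\Mb_{g,n}$ and of its boundary
$\Delta$. A stable graph $G$ with set of edges $E$ defines a gluing map
$$\xi_G:\Mb_G=\prod_v\Mb_{g_v,n_v}\longrightarrow\Mb_{g,n}.$$
Near a curve with dual graph $G$, the branches $\{t_e=0\}$ of $\Delta$
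correspond to the edges. If $e$ consists of the half-edges $x$ and $x'$, the
conormal bundle of its branch is $\psi_x+\psi_{x'}$. Taking residues gives
an exact sequence
\begin{equation}\label{EQ:RES}
0\to\Omega^1_{\Mb_G}(\log)\to\xi_G^*\Omega^1_{\Mb_{g,n}}(\log)
\to\cO^{E}\to0 .
\end{equation}

\begin{definition}
Let $\eta$ be a multisection of $\cE(A)$ on $\Mb_{g,n}$, and let
$m\in\bQ_{>0}^E$. We call $(G,m)$ a \textbf{pole} of $\eta$ if, near some
curve with dual graph $G$, some branch of $\eta$ contains a monomial
$\prod t_e^{\mu_e}$ with $\mu_e\le-m_e$ for all $e$.
\end{definition}

This does not depend on the coordinates or on the frames. We put
$|m|=\sum m_e$, and $m_x=m_e$ for a half-edge $x$ of $e$. We will use three
properties.
\begin{enumerate}[(P1)]
\item If $(G,m)$ is a pole, so is the pair obtained by contracting an edge
$e$ and forgetting $m_e$. Indeed, one reads the same series at a general
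nearby point with $t_e\ne0$.
\item Suppose that $(G,m)$ is a pole and that no $m_e$ can be increased.
Then the coefficient of $\prod t_e^{-m_e}$ is a non-zero multisection of
$\xi_G^*\cE(A-\sum_x m_x\psi_x)$ on $\Mb_G$, which we call the
\emph{leading coefficient}. Indeed, no other monomial contributes to it
under a change of coordinates or of frame.
\item Suppose that this leading coefficient has a pole of order $b>0$ along
a boundary divisor of $\Mb_G$, with graph $G^+$. Then $(G^+,(m,b))$ is a
pole of $\eta$, as one sees by expanding near a curve with graph $G^+$.
\end{enumerate}

\subsection{A concavity result}

The following consequence of the work of Hironaka and Matsumura lets us
pass from holomorphic to algebraic sections.

\begin{proposition}\label{PROP:CONCAVE}
Let $Y$ be a normal projective variety of dimension $N\ge2$, and let
$X\subset Y$ be a smooth open set whose complement has codimension at least
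two. Let $Z\subset X$ be a complete curve cut out on $Y$ by $N-1$ members of
a base point free ample linear system. Let $U\subset X$ be a connected open
neighbourhood of $Z$ in the classical topology. Then every holomorphic
section over $U$ of an algebraic vector bundle on $X$ extends to an
algebraic section over $X$.
\end{proposition}

\begin{proof}
The curve $Z$ is the preimage of a line under a finite map $Y\to\bP^N$. By
\cite[Theorems 2.7 and 3.3]{HiMa}, every formal-rational function along $Z$
is therefore a rational function on $Y$. By GAGA on the infinitesimal
neighbourhoods of $Z$, our section defines a formal section. Its
coefficients in a rational frame are then rational, so it agrees on $U$
with a rational section. The polar divisor of the latter misses $Z$. Since
$Z$ meets every non-zero effective divisor of $Y$, there are no poles.
\end{proof}

For $g\ge3$ the boundary of the Satake compactification of $\cM_g$ has
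codimension two. So the proposition applies, in particular with $U=X$, to
every variety $X$ which is finite and \'etale over $\cM_g$. Such varieties
dominate all finite \'etale coverings. Hence holomorphic forms on these
coverings, twisted by any algebraic line bundle, are algebraic.

\section{Holomorphic forms on coverings}

\begin{theorem}\label{THM:COVERS}
Let $0<p\le g-3$. Every algebraic $p$-form on a finite \'etale covering of
$\cM_{g,n}$ is logarithmic. For $n=0$ the same holds for every holomorphic
$p$-form.
\end{theorem}

By Proposition \ref{PROP:CONCAVE}, this is the case $a_i=0$ of the following
statement. The twist is there to allow an induction on $n$.

\begin{proposition}\label{PROP:MAIN}
Let $0\le p\le g-3$ and $a_1,\dots,a_n\in\bQ_{\ge0}$. Let $\eta\neq0$ be a
multisection of $\Omega^p_{\Mb_{g,n}}(\log)(-\sum a_i\psi_i)$. Then $\eta$
has no poles and all $a_i$ are zero.
\end{proposition}

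\begin{proof}
Recall that each class $\psi_i$ is nef and big. So, by Lemma \ref{LEM:BS},
it is enough to show that there are no poles.

\smallskip
\emph{Step 1: rational tails.} Suppose that $\eta$ has a pole along the
divisor $\Delta_{0,S}$, where the markings in $S$ lie on a rational tail.
Restrict the leading coefficient to $\Mb_{g,n-|S|+1}\times\{z\}$, for
general $z$. By \eqref{EQ:RES} we get a non-zero form of degree at most $p$,
twisted as in the statement, with a positive coefficient at the node. This
contradicts the induction hypothesis. For $n=0$ there are no such divisors.

\smallskip
\emph{Step 2: the choice of a stratum.} Call a stable graph
\emph{admissible} if all its vertices have positive genus. Suppose that
$\eta$ has a pole along some divisor. By Step 1 its graph is admissible.
Among all poles $(G,m)$ with $G$ admissible, choose one with $|m|$ maximal.
This is possible because there are finitely many graphs, and the exponents
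are discrete and bounded below. By (P2) there is a leading coefficient
$\sigma$ on $\Mb_G$.

We bound the poles of $\sigma$. By (P3) and maximality, it has no pole along
a divisor whose graph is admissible. There are two other kinds of divisors.
In the first, a component of genus one acquires a non-separating node. In
the second, a set $S$ of special points of a vertex $v$, with $|S|\ge2$,
moves onto a rational tail. We denote the latter divisor by $D_S$. Let
$H_v$ be the set of half-edges at $v$, markings excluded, and put
$$b_S=\min\{m_x: x\in S\cap H_v\},\qquad
b_S=0\ \text{ if } S\cap H_v=\emptyset .$$

We claim that the order of pole $b$ of $\sigma$ along $D_S$ is at most
$b_S$. We may assume $b>0$, so that $(G^+,(m,b))$ is a pole of $\eta$. If
$S\cap H_v=\emptyset$, contracting all the edges of $G$ contradicts Step 1.
Otherwise let $e$ be any edge with a half-edge in $S$. The only vertex of
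genus zero in $G^+$ is the new one. Contracting $e$ either merges it with a
vertex of positive genus or, if $e$ is a loop at the new vertex, gives it
genus one. So $G^+/e$ is admissible. By (P1) and maximality,
$$|m|-m_e+b\le|m| ,$$
and the claim follows.

To avoid the divisors of the first kind we fix the elliptic components. Put
$F_v=\Mb_{g_v,n_v}$ if $g_v\ge2$. If $g_v=1$, let $F_v$ be a general fibre
of $\Mb_{1,n_v}\to\Mb_{1,1}$. Then $\sigma$ is non-zero on $F=\prod F_v$.
The conormal bundle of $F$ in $\Mb_G$ is trivial. So, by \eqref{EQ:RES}, the
restriction of $\Omega^p_{\Mb_{g,n}}(\log)$ to $F$ has a filtration with
quotients of the form $\Omega^q_F(\log)$, $q\le p$. We apply Lemma
\ref{LEM:BS} to the first non-zero image of $\sigma$ in one of them. The
classes $\psi_i$ of the markings are $\bQ$-effective on $F$, so we obtain
\begin{equation}\label{EQ:KAPPA}
p\ge\sum_v\kappa(F_v,L_v),\qquad
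L_v=\sum_{x\in H_v}m_x\psi_x-\sum_S b_SD_S .
\end{equation}

\smallskip
\emph{Step 3: positivity.} The set $H_v$ is not empty, since $G$ is
connected and has an edge. Let $\pi:F_v\to F'_v$ forget the markings and
keep the points of $H_v$. For $x\in H_v$, let $\omega_x$ be the pullback of
$\psi$ from $\Mb_{g_v,1}$ by the map which keeps only $x$. It is the
pullback of a nef class on $F_v'$, and
$$\psi_x=\omega_x+\sum_{S\ni x}D_S,\qquad
\pi^*\psi_x=\omega_x+\sum_{S\ni x,\ |S\cap H_v|\ge2}D_S .$$
Hence
$$L_v=\sum_{x\in H_v}m_x\omega_x+
\sum_S\Big(\sum_{x\in S\cap H_v}m_x-b_S\Big)D_S .$$
Put $c=\min m_e>0$. The coefficient of $D_S$ is non-negative, and it is at
least $c$ when $|S\cap H_v|\ge2$. So, for any $x\in H_v$,
$$L_v=\pi^*(c\,\psi_x+\text{nef})+\text{effective}.$$
As $\psi_x$ is big on $F_v'$, we get $\kappa(F_v,L_v)\ge\dim F_v'$.

Let $s$ be the number of vertices of genus one. Then \eqref{EQ:KAPPA} gives
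$p\ge3g-3-|E|-s$. Since $G$ is admissible, it has at most $\sum g_v$
vertices. Therefore $s\le g$ and $|E|\le b_1(G)+\sum g_v-1=g-1$. It follows
that $p\ge g-2$, a contradiction.
\end{proof}

\begin{corollary}\label{COR:LEVEL}
Let $X\to\cM_g$ be the covering given by a finite index subgroup $\Gamma$
of the mapping class group.
\begin{enumerate}[(a)]
\item For $g\ge4$ we have $H^0(\Omega^1_X)=0$ if and only if
$H^1(\Gamma,\bC)=0$. This holds whenever $\Gamma$ contains the Torelli group.
\item If $\Gamma$ is the subgroup of level $\ell\geq2$, $p>0$ and
$g\ge2p^2+7p+2$, then $H^0(\Omega^p_X)=0$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) The space $H^1(X,\bC)$ is spanned by $F^1$ and its conjugate. It is zero
if $\Gamma$ contains the Torelli group, by \cite{Hai}.

(b) In this range $H^p(X,\bQ)=H^p(\cM_g,\bQ)$ by \cite{Put}. For
$3p\le2g-2$, the latter space is spanned by monomials in the classes
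$\kappa_i$ \cite{MW,Wah}. These have type $(p/2,p/2)$, so $F^pH^p=0$.
\end{proof}

\begin{question}
Is there a finite \'etale covering of $\cM_g$, $g\ge3$, with a holomorphic
form which is not closed?
\end{question}

\section{Holomorphic forms on $\cM_g$}

Let $g\ge3$ and $N=3g-3$, and write
$\Delta=\Delta_0\cup\dots\cup\Delta_{[g/2]}$. The Picard group of $\cM_g$ is
generated by the Hodge line bundle $\lambda$, which is big on $\Mb_g$, and
$K_{\Mb_g}(2\Delta)\simeq\lambda^{13}$ (see \cite{ACG}). We will prove the
following two results.

\begin{theorem}\label{THM:CLOSED}
Every holomorphic $p$-form on $\cM_g$ with $p<N$ is logarithmic. Hence all
holomorphic forms on $\cM_g$ are closed.
\end{theorem}

\begin{theorem}\label{THM:SHEAVES}
Let $p<N$ and $(g,p)\ne(31,89)$. If a line bundle $L$ on $\Mb_g$ has a
non-zero map to $\Omega^p_{\Mb_g}(\log)$, then $\kappa(L)\le0$.
\end{theorem}

Throughout the section we fix
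$$0\ne\eta\in H^0(\cM_g,\Omega^p\otimes\lambda^{-k}),\qquad k\ge0,\quad p<N .$$
We denote by $m_i$ its order of pole along $\Delta_i$, which is now an
integer. By \eqref{EQ:RES}, the leading coefficient along $\Delta_i$ has a
residue $\rho_i$, which is a twisted $(p-1)$-form. If $\rho_i=0$, the leading
coefficient is itself a twisted $p$-form. We let $\sigma_i$ be $\rho_i$ if
this is non-zero, and this $p$-form otherwise.

\subsection{The orders of the poles}

\begin{lemma}\label{LEM:KS}
Let $h\ge2$, let $C$ be the fibre of $\Mb_{h,n+1}\to\Mb_{h,n}$ over a smooth
curve $(C,y_1,\dots,y_n)$, and put $\omega=K_C(\sum y_j)$. Let $A$ be a line
bundle on $C$ such that $\Omega^q_{\Mb_{h,n+1}}(\log)|_C\otimes A^{-1}$ has a
non-zero section. Then $\deg A\le\deg\omega$. If $A=\omega$, then
$q=\dim\Mb_{h,n+1}$.
\end{lemma}

\begin{proof}
Let $Q$ be the cotangent space of $\Mb_{h,n}$ at the given point. We have
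$$0\to\textstyle\bigwedge^qQ\otimes A^{-1}\to
\Omega^q(\log)|_C\otimes A^{-1}\to
\bigwedge^{q-1}Q\otimes\omega\otimes A^{-1}\to0,$$
which gives the first assertion. Let $A=\omega$. The Kodaira--Spencer map
identifies $H^1(\omega^{-1})$ with $Q^*$. The coboundary
$\bigwedge^{q-1}Q\to\bigwedge^qQ\otimes Q^*$ is then the wedge product with
the identity of $Q$. It is injective unless $q-1=\dim Q$.
\end{proof}

\begin{lemma}\label{LEM:ORDERS}
We have $m_i\le1$ for all $i$. Moreover:
\begin{enumerate}[(a)]
\item if $m_i=1$ with $i\ge2$, then $p=N-1$ and $\rho_i=0$;
\item if $m_0=1$, then $m_1=1$, $p=N-1$ and $\rho_0=0$;
\item if $m_1=1$, then $k$ is odd, $p=N-1$, and $\sigma_1$ has top degree
along the factor $\Mb_{g-1,1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $i\ge1$ and $m_i\geq1$. Move the node along a component $C$ of genus at
least two. On this curve $\lambda$ is trivial and the conormal bundle of
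$\Delta_i$ is $K_C$. Apply Lemma \ref{LEM:KS}, with $A=K_C^{m_i}$, to the
components of $\sigma_i$ of each bidegree. We find that $m_i=1$ and that
$\sigma_i$ has top degree along the corresponding factor. If $i\ge2$ this
holds for both factors, so $\sigma_i$ has degree $N-1$. This proves (a).

Let $m_0\ge1$. Fix a general pointed curve $(C,y)$ of genus $g-1$, and glue
$y$ to a moving point $x\in C$. On this copy of $C$ in $\Mb_{g-1,2}$, the
bundle $\lambda$ is trivial and the conormal bundle of $\Delta_0$ is
$K_C(2y)$. The only boundary point is $x=y$, where $C$ meets $\Delta_1$
transversally. So Lemma \ref{LEM:KS} applies with $\omega=K_C(y)$ and
$A=K_C(2y)^{m_0}(-m_1y)$. Since $m_1\le1$, we get $m_0=m_1=1$. Then
$A=\omega$ and $\sigma_0$ has degree $N-1$. This proves (b).

Let $m_1=1$. The involution of the elliptic tail acts trivially on the
tangent space of $\Delta_1$. It acts by $-1$ on the normal bundle and on
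$\lambda$. Hence $k$ is odd. It remains to show that $p=N-1$, and by (b) we
may assume $m_0\le0$. On $\Mb_{1,1}\times\{(C,y)\}$, the part of $\sigma_1$
of degree zero along $\Mb_{1,1}$ is a regular section of $\lambda^{-k-1}$,
so it vanishes. Thus $\sigma_1$ has top degree along both factors.
\end{proof}

\subsection{A residue computation}

In this subsection $p=N-1$. Let $\Omega$ be a generator of
$K_{\Mb_g}(2\Delta)\otimes\lambda^{-13}$, and write
$\eta=\iota_\vartheta\Omega$. By Lemma \ref{LEM:ORDERS},
$$\vartheta\in H^0\big(\Mb_g,T(-\log\Delta)\otimes\lambda^w\big),
\qquad w=13-k .$$
This section vanishes along $\Delta_i$ exactly when $m_i\le0$. If $m_i=1$,
the vector field which it induces on $\Delta_i$ corresponds to $\rho_i$. So
the induced vector field is zero for $i\ne1$. For $i=1$ it is tangent to the
factor $\Mb_{1,1}$.

Let $i\ne1$. We use the classical plumbing coordinates \cite{Fay} near
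$\Delta_i$. Take a local universal family of the normalization, with
relative coordinates $\zeta$ and $z$ near the two branches of the node, and
glue by
$$(\zeta-x)(z-y)=r .$$
The moduli of the normalization, together with $x$, $y$ and $r$, are local
coordinates on $\Mb_g$. We keep the normalization, $z$ and $y$ fixed, and let
$x$ run over its component $C$, of genus $h\ge2$. The period matrix of the
normalization is constant, so we can trivialize $\lambda$ along this curve.
There we have
$$\vartheta(r)=\gamma r+O(r^2),\qquad \vartheta(y)=u(x)\,r+O(r^2).$$
The function $\gamma$ is regular on the compact curve $C$, so it is constant.

Replace $\zeta$ by $\phi(\zeta)$, and put
$\tilde y=y+\frac{\phi''(x)}{2\phi'(x)}r$. The gluing equation gives
$$(\phi(\zeta)-\phi(x))(z-\tilde y)=\phi'(x)\,r\,\big(1+O((\zeta-x)^2)\big).$$
On a fixed annulus around $y$ the last factor is $1+O(r^2)$. So, modulo
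$r^2$, the new coordinates are $\phi(x)$, $\tilde y$ and $\phi'(x)r$. It
follows that $u\,dx$ changes by $\frac\gamma2\,d\log\phi'$. Therefore, if
$f\,dx$ is a non-zero holomorphic differential on $C$, the expression
$u\,dx+\frac\gamma2\,d\log f$ is a globally defined $1$-form.

For $i\ge2$ the function $u$ has no singularities, and the residue theorem
gives $\gamma(h-1)=0$. Hence
\begin{equation}\label{EQ:NOPOLE}
m_i\le0\qquad\text{for } i\ge2 .
\end{equation}
For $i=0$ there is one singular point, and we get
\begin{equation}\label{EQ:RESIDUE}
\Res_{x=y}u\,dx=-\gamma(g-2).
\end{equation}

We now translate \eqref{EQ:RESIDUE} into a condition along $\Delta_1$. Fix a
general pointed curve $(C,y)$ of genus $g-1$, with the coordinate $z$. Write
the elliptic tail as $\bC^*/q^{\mathbb Z}$, with $q=e^{2\pi i\tau}$. Let $t$
be the coordinate on the normal bundle of $\Delta_1$ given by $z$ and by the
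logarithm on $\bC^*$. Let $E_4$ and $E_6$ be the normalized Eisenstein
series, and let $\sD=(E_4^3-E_6^2)/1728$. The functions
$$a=t^4E_4,\qquad b=t^6E_6$$
are invariant under $\mathrm{SL}_2(\mathbb Z)$. Over
$\Mb_{1,1}\times\{(C,y)\}$, the restriction of $\vartheta$ is a vector field
$$\vartheta_0=A(q)\,q\partial_q+B(q)\,t\partial_t$$
of weight $w$ on the normal bundle.

\begin{proposition}\label{PROP:CUSP}
Suppose that $m_1=1$ and $g\ne31$. Then $k=1$, $m_0=1$, $\gamma\ne0$,
$A=\gamma E_4E_6$, and
$$\vartheta_0=\gamma\,\sD\,(\alpha\,a\partial_a+\beta\,b\partial_b),
\qquad\alpha=8(31-g),\quad\beta=-12(g+41).$$
\end{proposition}

\begin{proof}
In the plumbing along $\Delta_0$, take $x$ near $y$ and $\zeta=z$. Put
$s=x-y$ and $r=-s^2\hat q$. In the variable $\xi=(z-y)/s$, the gluing is the
M\"obius transformation $(\xi_1-1)\xi_2=-\hat q$. Its fixed points $\xi_\pm$
satisfy $\xi_+-\xi_-=\sqrt{1-4\hat q}$, and its multiplier is
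$q=\hat q+O(\hat q^2)$. So our curve is obtained by plumbing $C$ at $y$ with
the curve $\bC^*/q^{\mathbb Z}$ at $\xi=\infty$, with parameter $s$. Hence the
moduli of $C$, together with $y$, $s$ and $\hat q$, are coordinates near a
point of $\Delta_0\cap\Delta_1$, where $\Delta_0=\{\hat q=0\}$ and
$\Delta_1=\{s=0\}$. The logarithmic coordinate on the tail is
$\log\frac{\xi-\xi_-}{\xi-\xi_+}=\sqrt{1-4\hat q}\;\xi^{-1}+\cdots$. Thus, on
the normal bundle of $\Delta_1$,
\begin{equation}\label{EQ:T}
t=s\sqrt{1-4\hat q}.
\end{equation}

Since $\vartheta$ induces the zero field on $\Delta_0$, we can write
$\vartheta(s)=s\hat q\,(c+O(s,\hat q))$. The involution of the tail exchanges
$x$ and $y$. It preserves $\vartheta$ in a suitable frame of $\lambda^w$,
because $w$ is even. So the function $\vartheta(x+y)$ is even in $s$, for
fixed $x+y$. It vanishes on $\Delta_0$ and on $\Delta_1$, so it is divisible
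by $s^2\hat q$. Therefore
$$\vartheta(y)=-\tfrac12s\hat q\,(c+O(s,\hat q)),\qquad u=\frac{c}{2s}+O(1).$$
By \eqref{EQ:RESIDUE} we have $c=-2\gamma(g-2)$. Now \eqref{EQ:T} gives
$$A=\gamma+O(q),\qquad B=(c-2\gamma)q+O(q^2)=-2\gamma(g-1)q+O(q^2).$$
Since $E_4=1+240q+\cdots$ and $E_6=1-504q+\cdots$, we obtain
$$t^{-4}\vartheta_0(a)=\gamma\alpha\,q+O(q^2),\qquad
t^{-6}\vartheta_0(b)=\gamma\beta\,q+O(q^2).$$
These are cusp forms for $\mathrm{SL}_2(\mathbb Z)$ of weights $w+4$ and
$w+6$, where $w\le12$.

If $\gamma=0$, they vanish to order two and have weight less than $24$, so
they are zero. Then $\vartheta_0=0$, contrary to $m_1=1$. Hence $\gamma\ne0$,
which means $m_0=1$. As $g\ne31$, both cusp forms are non-zero. The only
weights up to $18$ with non-zero cusp forms are $12$, $16$ and $18$. So
$w=12$, and the two forms are $\gamma\alpha\sD E_4$ and $\gamma\beta\sD E_6$.
Finally we apply $\vartheta_0$ to $\log(a^3/b^2)$. Since
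$3\alpha-2\beta=1728$ and $q\partial_q\log(E_4^3/E_6^2)=1728\,\sD/(E_4E_6)$,
we get $A=\gamma E_4E_6$.
\end{proof}

\subsection{Concluding the proofs of Theorems \ref{THM:CLOSED} and
\ref{THM:SHEAVES}}

By Lemma \ref{LEM:ORDERS} and \eqref{EQ:NOPOLE}, if $\eta$ has any pole, then
$m_1=1$, $k$ is odd and $p=N-1$.

\begin{proof}[Proof of Theorem \ref{THM:CLOSED}]
Here $k=0$, so there are no poles. Logarithmic forms are closed, and so are
forms of top degree.
\end{proof}

The description of the stable cohomology recalled in the proof of Corollary
\ref{COR:LEVEL} now gives the following.

\begin{corollary}\label{COR:STABLE}
For $g\ge3$ and $0<3p\le2g-2$ we have $H^0(\cM_g,\Omega^p)=0$.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{THM:SHEAVES}]
Suppose that $\kappa(L)>0$. Then $L|_{\cM_g}\simeq\lambda^k$ with $k>0$, since
a non-positive power of $\lambda$ has at most one independent section on
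$\cM_g$. The given map restricts to a section $\eta$ of
$\Omega^p\otimes\lambda^{-k}$. As $\lambda$ is big and $p<N$, Lemma
\ref{LEM:BS} shows that $\eta$ has a pole. So $p=N-1$ and $m_1=1$. By
hypothesis $g\ne31$, and Proposition \ref{PROP:CUSP} applies. In particular
$k=m_0=1$.

A non-zero section of $L^d$ gives a section $f$ of $\lambda^d$ on $\cM_g$
such that $f^{1/d}\eta$ has no poles along $\Delta$. The section $f$ extends
to the normalized Satake compactification, and hence to $\Mb_g$. It vanishes
to order at least $d$ along $\Delta_0$. By Pandharipande \cite{Pan}, an
effective divisor of class $d\lambda-\sum b_i\delta_i$, with all $b_i\ge0$,
satisfies $(g+4)d\ge60\,b_0$. Hence $g\ge56$, and $\alpha$ and $\beta$ are
both negative.

The form $f^{1/d}\eta$ is logarithmic on a generically finite covering of
$\Mb_g$, so it is closed. Expand it along $\Delta_1$, over a general $(C,y)$.
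Up to a volume form on $\cM_{g-1,1}$, the lowest term of $f^{1/d}\Omega$ is
$\Phi\,\frac{dt}t\wedge\frac{dq}q$. Here $\Phi=t^\mu\varphi(\tau)$, with
$\mu\in\bQ$, and $\varphi^d$ is a non-zero holomorphic function on the upper
half-plane. The lowest term of the equation
$d(f^{1/d}\iota_\vartheta\Omega)=0$ is
$$q\partial_q(A\Phi)+\mu B\Phi=0 .$$
Multiplying by $A$, we see that $P=A\Phi$ satisfies $\vartheta_0(P)=0$.

The function $a^\beta b^{-\alpha}$ is also killed by $\vartheta_0$. It is
homogeneous in $t$ of degree $4\beta-6\alpha\ne0$. Put
$\nu=\mu/(4\beta-6\alpha)$. Then $P/(a^\beta b^{-\alpha})^\nu$ depends only
on $\tau$ and is killed by $\vartheta_0$, so it is a non-zero constant. On
the other hand $A=\gamma E_4E_6$, so $P$ tends to zero at the zeros of $E_4$
and at those of $E_6$. Hence $\nu\beta>0$ and $-\nu\alpha>0$. This is
impossible, since $\alpha$ and $\beta$ have the same sign.
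\end{proof}

\subsection{Rational fibrations}

Recall from \cite{Cam} that a smooth projective variety is \emph{special} if,
for every $p>0$, no invertible subsheaf of $\Omega^p$ has Iitaka dimension
$p$.

\begin{corollary}
Let $g\ge3$.
\begin{enumerate}[(a)]
\item Let $\pi:\cM_g\dashrightarrow Y$ be a dominant rational map to a smooth
projective variety of dimension $p<3g-3$, with $(g,p)\ne(31,89)$. Then
$\kappa(Y)\le0$.
\item A smooth projective model $M$ of the coarse moduli space is either
special or of general type.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) The map $\pi$ is defined on $\Mb_g$ outside a closed set of codimension
at least two. So $\pi^*K_Y$ extends to an invertible subsheaf
$L\subset\Omega^p_{\Mb_g}$ with $\kappa(L)\ge\kappa(Y)$, and Theorem
\ref{THM:SHEAVES} applies.

(b) For $g=31$ the variety $M$ is of general type \cite{HM}. Let $g\neq31$,
and pull back by $\Mb_g\dashrightarrow M$ as in (a). We find that an
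invertible subsheaf of $\Omega^p_M$ of Iitaka dimension $p>0$ can exist only
for $p=3g-3$. In that case $K_M$ is big.
\end{proof}

Our method does not exclude targets of Kodaira dimension zero, for which
$k=0$.

\begin{question}
Can $\cM_g$ dominate a non-uniruled variety $Y$ with $0<\dim Y<3g-3$?
\end{question}

\end{document}
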